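# Uniform genus bounds for Jacobians that are powers of an elliptic curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a curve over ℚ whose Jacobian is ℚ-isogenous to a power of an elliptic curve has genus less than $10^{20}$. We also prove that, for each $d$, only finitely many complex curves of genus at least 2 have field of moduli of degree at most $d$ and Jacobian isomorphic to a power of an elliptic curve. Both results are unconditional and uniform in the elliptic curve.

## 1. Introduction

Throughout, $C$ is a smooth projective geometrically connected curve of genus $g\ge2$, and $(J,\lambda)$ is its principally polarized Jacobian. Isogenies and isomorphisms of abelian varieties need not respect polarizations. An isogeny has *exponent dividing $N$* if $N$ kills its kernel.

Ekedahl and Serre [ES] asked whether $g$ is bounded when $J$ is isogenous to a product of elliptic curves. They also asked about Jacobians isomorphic to such a product. The largest known genus for the first problem is 1777 [Rec]. For the second, Beauville [Be] gives examples of genus 4 and 10.

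### Previous results

Over number fields, the known bounds restrict the elliptic curve.

* Chen, Lu and Zuo [CLZ, Thm. 1.2], adapting Kukulies [Ku], take $C$ and $E$ over a number field $F$ and an isogeny $J\to E^g$. Assuming Sato–Tate for $E$, they bound $g$ in terms of $[F:\mathbb Q]$, the degree of the isogeny, and the height of $E$.
* They also prove finiteness for elliptic curves with complex multiplication (CM) that are defined over the same field $F$ of bounded degree [CLZ, Thms. 1.3, 1.4]. This hypothesis leaves only finitely many $j$-invariants.
* Park [Pa, §4.2] gives a bound without Sato–Tate, depending on the norm of a supersingular prime of $E$. Question 1.2 of [Pa] asks for a bound depending only on the number field when $J$ is isomorphic to a product of elliptic curves.

The elliptic curve need not be defined over the field of moduli of $C$. Gélin, Howe and Ritzenthaler [GHR] listed, under GRH, the genus 2 curves with field of moduli ℚ and $J\cong E^2$, where $E$ has CM by a maximal order. Narbonne [Na], with an appendix by Fité and Guitart, treated products of curves with the same maximal order in genus 2 and 3 unconditionally. These methods handle one genus at a time.

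### New results

**Theorem A.** If $C$ is defined over ℚ and $J$ is ℚ-isogenous to $E^g$ for an elliptic curve $E/\mathbb Q$, then $g<10^{20}$.

This settles the Ekedahl–Serre boundedness question over ℚ for powers. It also answers Park's question for isomorphisms over ℚ: if $J\cong\prod E_i$ over ℚ, the $E_i$ are all ℚ-isogenous, since otherwise $\lambda$ would decompose.

**Theorem B.** Let $C$ be a complex curve whose field of moduli has degree at most $d$ over ℚ.

1. If $E$ has no CM and there is an isogeny $E^g\to J$ of exponent dividing $N$, then $g\le 1+256\,N^4\,2^{48dN^8}$.
2. If $E_1,\dots,E_g$ have CM by the same order and there is an isogeny $\prod E_i\to J$ of exponent dividing $N$, then
$$g\le c\,\big(d^7+(\log 2N)^{c}\big)$$
for an absolute, ineffective constant $c$. For given $d$ and $N$ there are only finitely many such $C$.

This removes the height and Sato–Tate hypotheses from [CLZ, Thm. 1.2]. It also replaces the degree of the isogeny by its exponent, and it assumes nothing about the fields of definition of the elliptic curves.

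**Corollary C.** For each $d$, only finitely many complex curves, of all genera $g\geq 2$ together, have field of moduli of degree at most $d$ and Jacobian isomorphic to a power of an elliptic curve. The same holds for products of elliptic curves with CM by a common order.

In particular, the classification begun in [GHR] and [Na] is empty in all sufficiently large genera. The unrestricted Ekedahl–Serre question over ℂ is not settled here.

### Method

We use the dictionary of [GHR, §§3.1, 3.3], extended to higher rank in [Na]. A polarization on a power of an elliptic curve is a definite lattice, and in the CM case a small field of moduli forces this lattice to be similar to its multiples by ideals.

Without CM, we show that reduction at one prime produces short lattice vectors, hence maps $C\to E$ of small degree.

With CM, we show that the similitudes attached to different ideal classes are mostly orthogonal. This bounds the class number well enough to guarantee many small inert primes. The curve degenerates at each of them, which makes its Faltings height too large. The idea of comparing degenerations with the height comes from [Ku] and [CLZ].

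## 2. Standard facts

For a homomorphism $x$ of principally polarized abelian varieties, $x^\dagger$ denotes its adjoint.

**(T) Torelli** [Se]. We have $\operatorname{Aut}(J,\lambda)=\pm\operatorname{Aut}(C)$. If $(J,\lambda)$ has a model over a perfect field, then so does $C$, and its Jacobian becomes isomorphic to the given model over an extension of degree at most 2.

**(R) Reduction** [DM, Thm. 2.4], [BLR, Ch. 9]. If $J$ has good reduction over a discretely valued field with perfect residue field, then $C$ has stable reduction over that field. The geometric special fibre is a tree of smooth curves $X$, and $\bar J=\prod_X\operatorname{Jac}(X)$ with the product polarization.

**(CS) Castelnuovo–Severi** [St, Thm. 3.11.3]. A function field generated by subfields of genera $g_1,g_2$ and indices $a,b$ has genus at most $ag_1+bg_2+(a-1)(b-1)$.

## 3. Elliptic curves with endomorphism ring ℤ

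**Lemma 3.1.** Over an algebraically closed field $k$ of characteristic 0, let $f_i:C\to E$ be maps of degree at most $n$ whose pulled-back differentials span $H^0(C,\Omega^1)$. Then $g\le n^2+1$.

*Proof.* Let $F_j$ be the compositum of the fields $f_i^*k(E)$ for $i\le j$. Let $g_j$ be its genus and $n_j=[k(C):F_j]$. The last $F_j$ has genus at least $g$, so it equals $k(C)$.

Discard redundant maps, so that $a_j=[F_{j+1}:F_j]\ge2$. The index of $f_{j+1}^*k(E)$ in $F_{j+1}$ is at most $n/n_{j+1}$, so (CS) gives
$$n_{j+1}(g_{j+1}-1)\le n_j(g_j-1)+a_jn .$$
Since $g_1=1$, summing gives $g-1\le n\sum a_j\le n\prod a_j\le n^2$. ∎

**Proposition 3.2.** Let $C$ and $E$ be defined over a number field $k$, with $\operatorname{End}_k(E)=\mathbb Z$. Let $\varphi:E^g\to J$ be a $k$-isogeny of exponent dividing $N$. If $k$ has a place $v$ with residue field $\mathbb F_q$, then
$$g\le 1+N^4B^2,\qquad B=\max(N,16q^{12}).$$
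If $E$ has potentially multiplicative reduction at $v$, then moreover $N>1$.

*Proof.* Give the rank $g$ lattice $L=\operatorname{Hom}_k(E,J)$ the positive definite form $\langle x,y\rangle=x^\dagger y\in\mathbb Z$. We call $\langle x,x\rangle$ the norm of $x$. Composing an Abel–Jacobi embedding with $x^\dagger$ gives a map $C_{\bar k}\to E_{\bar k}$ of degree $\langle x,x\rangle$. Vectors spanning $L_{\mathbb Q}$ give maps whose differentials span $H^0(C,\Omega^1)$.

There is an isogeny $\psi:J\to E^g$ with $\varphi\psi=N$. Write $\varphi=(x_i)$ and $\psi=(y_i^\dagger)$ with $x_i,y_i\in L$. Then $Nz=\sum\langle y_i,z\rangle x_i$ for all $z\in L_{\mathbb Q}$. Hence the dual lattice satisfies
$$NL^\vee\subset L.\tag{1}$$
By (1) and Lemma 3.1, it suffices to show that the vectors of $L^\vee$ of norm at most $B$ span $L_{\mathbb Q}$.

*Case 1: potentially good reduction.* The curve $E$ acquires good reduction over a finite totally ramified extension of $k_v$. Indeed, take the fixed field of a Frobenius lift together with the kernel of the action of inertia on $T_\ell E$, for $\ell\nmid q$. So $\bar J$ is $\mathbb F_q$-isogenous to $\bar E^g$. Let $\pi$ be a Frobenius eigenvalue of $\bar E$.

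There is $1\le n\le12$ such that $2\operatorname{Re}\pi^n\ge q^{n/2}$ and all endomorphisms of $\bar E$ are defined over $\mathbb F_{q^n}$. If $\bar E$ is ordinary, the second condition is automatic, and the pigeonhole principle gives $n\le5$. If $\bar E$ is supersingular, $\pi^2/q$ is a root of unity of order at most 6, and we take $n$ to be twice that order.

Let $X$ be a component of genus $g_X>0$ of the special fibre. Let $e_X$ be the self-adjoint projector of $\bar J$ onto $\operatorname{Jac}(X)$. It is defined over $\mathbb F_{q^n}$, hence so is $X$. Counting points, as in [EHR], gives
$$0\le\#X(\mathbb F_{q^n})=q^n+1-2g_X\operatorname{Re}\pi^n .$$
Since $g_X$ is an integer, it follows that $g_X\le q^6$.

The group $M_X=e_XL\subset\operatorname{Hom}(\bar E,\operatorname{Jac}X)$ has rank $r\le4g_X$. It carries the positive definite integer-valued form $Q_X(m)=m^\dagger m$, and
$$\langle x,x\rangle=\sum_XQ_X(e_Xx).\tag{2}$$
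Banaszczyk's inequality [Ba] for successive minima states that $\lambda_1(M_X)\lambda_r(M_X^\vee)\le r$. As $\lambda_1(M_X)\geq1$, there are $r$ independent linear forms $z:M_X\to\mathbb Z$ with $z(m)^2\le r^2Q_X(m)$.

By (2), the forms $z\circ e_X$ are vectors of $L^\vee$ of norm at most $r^2\le16q^{12}$. As $X$ varies they span, because $L\to\bigoplus M_X$ is injective.

*Case 2: potentially multiplicative reduction.* Over a finite extension of $k_v$, the curve $E$ is a Tate curve with parameter $t$, and $J$ has split toric reduction. The period lattice of $J$ is $H=H_1(\Gamma,\mathbb Z)$, where $\Gamma$ is the dual graph of the stable reduction. The monodromy pairing, divided by $v(t)$, is
$$(a,b)=\sum_e\ell_e\,a_eb_e$$
with edge lengths $\ell_e>0$ [Gr, §§10, 12].

Each $x\in L$ sends the period $t$ to some $a_x\in H$. By functoriality of the pairing, $x^\dagger$ induces the map $H\to\mathbb Z$, $b\mapsto(a_x,b)$, on period lattices. In particular $(a_x,a_y)=\langle x,y\rangle$. So we may write $L\subset H\subset L^\vee$, and (1) gives $(H,H)\subset N^{-1}\mathbb Z$.

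We now simplify $\Gamma$ without changing $H$ or its form, as in [CV]. Contract all bridges. Whenever two edges form a cut, contract one and add its length to the other. The resulting graph has no cut with at most two edges.

If $e$ is a loop of this graph, then $\ell_e=(e,e)$. Otherwise, Menger's theorem gives two edge-disjoint paths joining the ends of $e$ and avoiding $e$. These yield cycles $a,b$ with $(a,b)=\ell_e$. In both cases $\ell_e\ge1/N$.

Therefore each coordinate $a\mapsto a_e$ is a vector of $H^\vee\subset L^\vee$ of norm at most $N$, and these vectors span. If $N=1$, we obtain a map $C\to E$ of degree 1, which is impossible. ∎

### Proof of Theorem A

Since $E$ is defined over ℚ, we have $\operatorname{End}_{\mathbb Q}(E)=\mathbb Z$. Let $x_1,\dots,x_g$ be a basis of $L=\operatorname{Hom}_{\mathbb Q}(E,J)$. We show that $\varphi=(x_i):E^g\to J$ has exponent at most 326.

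Put $U=H_1(E(\mathbb C),\mathbb Z)$ and $T=U\otimes\hat{\mathbb Z}$. Let $R\subset\operatorname{End}(T)$ be the closed subring generated by the Galois action. Let $\iota$ be complex conjugation, and let $u_\pm\in U$ be primitive eigenvectors of $\iota$ with eigenvalues $\pm1$.

The groups $T/Ru_\pm$ are procyclic. Each finite quotient corresponds to a cyclic ℚ-isogeny onto $E$, which has degree at most 163 by Mazur and Kenku [Ma, Ke]. So both groups are finite. Let $m$ be the least common multiple of their orders. Choosing the appropriate sublattice at each prime shows that $m$ is also the degree of a cyclic ℚ-isogeny, so $m\le163$.

Given $A\in\operatorname{End}(T)$, choose $r_\pm\in R$ with $mAu_\pm=r_\pm u_\pm$. Since $(1\pm\iota)T\subset\hat{\mathbb Z}u_\pm$, we get
$$2mA=r_+(1+\iota)+r_-(1-\iota)\in R .$$

Put $N=2m$, and use $\varphi$ to write $U^g\subset\Lambda\subset U_{\mathbb Q}^g$, where $\Lambda=H_1(J(\mathbb C),\mathbb Z)$. The lattice $\Lambda\otimes\hat{\mathbb Z}$ is Galois-stable, so $\Lambda$ is stable under the diagonal action of $N\operatorname{End}(U)$.

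Let $(w_i)\in\Lambda$ and $\xi\in\operatorname{Hom}(U,\mathbb Z)$. Then $(N\xi(w_i)u)_i\in\Lambda$ for every $u\in U$. This says that $\sum N\xi(w_i)x_i\in L_{\mathbb Q}$ maps $U$ into $\Lambda$, so it lies in $L$. Thus $N\xi(w_i)\in\mathbb Z$ for all $\xi$ and $i$, that is, $N\Lambda\subset U^g$.

Proposition 3.2 with $q=2$ now gives $g\le1+326^4\cdot2^{32}<10^{20}$. ∎

### Proof of Theorem B(1)

Let $M$ be the field of moduli, $\varphi$ the given isogeny, and $\tau\in\operatorname{Aut}(\mathbb C/M)$. There is a composite isogeny $E^g\to J\cong J^\tau\to(E^\tau)^g$ of exponent dividing $N^2$.

This composite is an integer matrix followed by $u\times\dots\times u$, where $u$ is a cyclic isogeny generating $\operatorname{Hom}(E,E^\tau)$. Hence $\ker u\subset E[N^2]$. There are at most $N^4$ such cyclic subgroups, so $[M(j(E)):M]\le N^4$.

Choose a model of $E$ over $M(j(E))$ and adjoin $E[N]$. Over the resulting field $\ker\varphi$ is rational. So is $\varphi^*\lambda$, which is given by an integer matrix. Thus $J$, $\varphi$ and $\lambda$ descend to this field.

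By (T), Proposition 3.2 applies over a field of degree at most $2dN^8$. A place above 2 has $q\le2^{2dN^8}$, which gives the stated bound. ∎

## 4. Complex multiplication: similitudes and class numbers

In §§4–6 we assume the hypotheses of Theorem B(2). Let $\mathcal O$ be the common order. Let $f$ be its conductor and $K\subset\mathbb C$ its fraction field, of discriminant $-D$ and class number $h_K$. Let $\gamma$ be the gonality of $C$, and put
$$y=\max\Big(\sqrt{g/2},\ \frac{g}{2\gamma}\Big).$$
Then $y\ge1$, $g\le2y^2$ and $g/\gamma\le2y$.

Let $\Lambda_0=H_1(\prod E_i,\mathbb Z)$, a projective $\mathcal O$-module, and let $\Lambda=H_1(J,\mathbb Z)$. Then
$$\Lambda_0\subset\Lambda\subset N^{-1}\Lambda_0\subset V:=\Lambda_{\mathbb Q}\cong K^g .$$
The Rosati involution $\dagger$ on $\operatorname{End}^0(J)=\operatorname{End}_K(V)$ is the adjoint for a positive definite Hermitian form. We regard $G=\operatorname{Aut}(C)$ as a subgroup of $\mathrm{GL}_K(V)$, and $\operatorname{tr}$ denotes the $K$-linear trace.

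Let $\mathcal G$ be the group of pairs $(P,s)$, with $P\in\mathrm{GL}_K(V)$ and $s$ a finite idèle of $K$, such that
$$P\Lambda=s\Lambda,\qquad P^\dagger P\in\mathbb Q_{>0},\qquad PGP^{-1}=G .$$
Comparing covolumes gives $P^\dagger P=\operatorname{Nm}(s\mathcal O)$. This is the equation $P^*MP=nM$ of [GHR, §3.3]. We often write $P$ for the pair. Its *class* in $\operatorname{Pic}(\mathcal O)$ or $\operatorname{Cl}(K)$ is that of $s$.

**Lemma 4.1.** The images of $\mathcal G$ in $\operatorname{Pic}(\mathcal O)$ and in $\operatorname{Cl}(K)$ have index at most $d$.

*Proof.* Let $\tau\in\operatorname{Aut}(\mathbb C)$ fix $K$ and the field of moduli $M$. Choose $s$ with Artin symbol $\tau|_{K^{\rm ab}}$.

Apply the main theorem of complex multiplication [Sh, Thm. 5.4] to each $E_i$, and pass to the quotient $J$. This identifies $J^\tau$ with $V_{\mathbb R}/s^{-1}\Lambda$ in such a way that $\tau$ acts on torsion points by $s^{-1}$.

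Multiplication by $s$ commutes with $\operatorname{End}_K(V)$. So an endomorphism and its $\tau$-conjugate have the same matrix. In particular, the Rosati involution of $J^\tau$ is again $\dagger$, and $\operatorname{Aut}(C^\tau)$ is again $G$.

An isomorphism $C^\tau\to C$ therefore induces a map $P$ that satisfies $Ps^{-1}\Lambda=\Lambda$, normalizes $G$, and preserves $\dagger$ under conjugation. The last property makes $P^\dagger P$ central, hence a positive rational number. So $(P,s)\in\mathcal G$. Since $[KM:K]\le d$, the lemma follows. ∎

**Lemma 4.2.** We have $\#\operatorname{Pic}(\mathcal O)\le dN^4g^6$. Consequently $\log f\ll\log(dNg)$.

*Proof.* Let $(P,s)\in\mathcal G$ and $\mathfrak a=s\mathcal O$. From $P\Lambda_0\subset N^{-1}\mathfrak a\Lambda_0$ we get $N\operatorname{tr}P\in\mathfrak a$. Also $|\operatorname{tr}P|^2\le g^2\operatorname{Nm}\mathfrak a$.

So if $\operatorname{tr}P\ne0$, then $N(\operatorname{tr}P)\mathfrak a^{-1}$ is an ideal of $\mathcal O$ of index at most $(Ng)^2$. A rank 2 lattice has at most $x^2$ sublattices of index at most $x$. Hence at most $(Ng)^4$ classes contain an element of $\mathcal G$ of nonzero trace.

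By Lemma 4.1 we can greedily choose $P_1,\dots,P_r\in\mathcal G$ with $\operatorname{tr}(P_i^{-1}P_j)=0$ for $i<j$ and
$$r\ge\frac{\#\operatorname{Pic}(\mathcal O)}{d(Ng)^4}.$$
These elements are orthogonal for the definite form $\operatorname{tr}(X^\dagger Y)$, so $r\le g^2$.

The last assertion follows from the class number formula for orders, which gives $\#\operatorname{Pic}(\mathcal O)\gg\sqrt f$. ∎

We need a much sharper bound for $h_K$.

**Lemma 4.3.** Let $(P,s)\in\mathcal G$, and let $W\subset V$ be a $P$-stable $K$-subspace. If $\operatorname{tr}(P|_W)\ne0$, then $s^2\mathcal O_K$ is principal.

*Proof.* We may assume $D>4$, since otherwise $h_K=1$. Some power of $s$ acts on $\Lambda$ as an element of $K^\times$, and a unitary automorphism of $\Lambda$ has finite order. So for some even $m$ we have $P^m=\beta\in K^\times$ with $\beta\mathcal O_K=s^m\mathcal O_K$.

Fix $\alpha$ with $\alpha^m=\beta$. The nonzero trace lies in $K$ and equals $\alpha$ times a sum of $m$-th roots of unity. Hence $\alpha\in K(\mu_m)$.

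The rest is Schinzel's theorem on abelian binomials [Sc], whose short proof we include. For $\rho\in\operatorname{Gal}(K(\mu_m)/K)$, put $c_\rho=\rho(\alpha)/\alpha\in\mu_m$, and let $\rho$ act on $\mu_m$ by the exponent $a_\rho$. Commutativity gives
$$c_{\rho'}^{\,a_\rho-1}=c_\rho^{\,a_{\rho'}-1}.$$
Since $\mu_m\cap K=\{\pm1\}$, there are integers $n_\rho$ with $\sum n_\rho(a_\rho-1)\equiv2\pmod m$. Put $\zeta=\prod c_\rho^{n_\rho}$. Then $c_{\rho'}^2=\rho'(\zeta)/\zeta$ for all $\rho'$, so $b=\alpha^2/\zeta$ lies in $K$. Finally $b^m=\beta^2$, so $b$ generates $s^2\mathcal O_K$. ∎

**Proposition 4.4.** We have $h_K\le1360\cdot4^{\omega(D)}\,d\,y^3$, where $\omega(D)$ is the number of prime factors of $D$.

*Proof.* Let $S$ be the image of $\mathcal G$ in $\operatorname{Cl}(K)$, and let $r_j$ be the number of $j$-th powers of elements of $S$. Genus theory gives $\#\operatorname{Cl}(K)[4]\le4^{\omega(D)}$. Hence $h_K\le4^{\omega(D)}d\,r_4$. It suffices to prove $r_4\le1360y^3$.

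*Case 1: $C/G$ has positive genus.* Then $W=V^G$ is nonzero and $\mathcal G$-stable. A commutator in $\mathcal G$ has $s=1$, so it is an automorphism of $(J,\lambda)$. By (T) it acts on $W$ by $\pm1$.

The operators $P^2|_W$ therefore commute. They are diagonalizable, so they span a $K$-space of dimension at most $\dim W\le g$.

Choose $r_4$ elements $P_i$ whose classes have distinct fourth powers. By Lemma 4.3, the operators $P_i^2|_W$ are pairwise orthogonal. Hence $r_4\le g\le2y^2$.

*Case 2: $C/G\cong\mathbb P^1$.* Then $\gamma\le|G|$. Give $\operatorname{End}_K(V)$, which has dimension $2g^2$ over ℚ, the inner product $\operatorname{Tr}_{K/\mathbb Q}\operatorname{tr}(X^\dagger Y)$. Let $\mathcal A$ be the ℚ-span of $G$.

Choose $r_2$ elements $P_i$ whose classes have distinct squares. By Lemma 4.3 the spaces $P_i\mathcal A$ are pairwise orthogonal. So
$$r_2\dim\mathcal A\le2g^2 .\tag{3}$$

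Let $\theta$ be the character of $G$ on $H_1(C,\mathbb Q)$. For $\sigma\ne1$ we have $\theta(\sigma)=2-\#\operatorname{Fix}\sigma$. Riemann–Hurwitz gives $\sum_{\sigma\ne1}\#\operatorname{Fix}\sigma=2g-2+2|G|$. Using $|G|\le84g$, we obtain
$$\sum_\sigma|\theta(\sigma)|\le4g+4|G|\le340g,\qquad\sum_\sigma\theta(\sigma)^2\le680g^2 .$$
The Gram matrix $(\theta(\sigma^{-1}\sigma'))$ has rank $\dim\mathcal A$ and trace $2g|G|$. Cauchy–Schwarz applied to its eigenvalues gives
$$\dim\mathcal A\ge\frac{(2g|G|)^2}{680g^2|G|}=\frac{|G|}{170}.$$
By (3), $r_4\le r_2\le340g^2/\gamma\le1360y^3$. ∎

## 5. Complex multiplication: inert primes

We define the *thickness* of a node $uw=t$ of a stable model over $\bar{\mathbb Z}_p$ as the valuation of $t$, normalized so that $p$ has valuation 1.

**Lemma 5.1.** Let $p\le y$ be inert in $K$, with $p\nmid6Nf$. For every embedding $\bar{\mathbb Q}\to\bar{\mathbb Q}_p$, each node of the stable reduction of $C$ has thickness at least $1/24$, and each component has genus at most $g/2$.

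*Proof. Thickness.* The ring class field of $\mathcal O$ is unramified at $p$, so the $E_i$ have models over $\mathbb Q_p^{\rm nr}$. As $p\ge5$, they have good reduction over its unique extension $F$ of degree 12.

Their prime-to-$p$ torsion is then $F$-rational, and hence so are all homomorphisms between them. Thus the kernel of $\prod E_i\to J$ and the pull-back of $\lambda$ are defined over $F$. So $(J,\lambda)$ has a model over $F$ with good reduction. By (T) and (R), $C$ has a stable model over an extension of $\mathbb Q_p^{\rm nr}$ of degree at most 24.

*Genus.* We use a gonality version of Ekedahl's bound for superspecial curves [Ek]. The $\bar E_i$ are supersingular, and the isogeny $\prod\bar E_i\to\bar J$ has degree prime to $p$. Hence Frobenius vanishes on $H^1(\bar J,\mathcal O_{\bar J})$, and so on $H^1(X,\mathcal O_X)$ for each component $X$.

Let $X$ have genus $g_X>0$ and gonality $\gamma_X$. A function $w$ of degree $\gamma_X$ is separable, so it is unramified at some point $x$. Let $t$ be a uniformizer at $x$. Frobenius sends the class of the principal part $t^{-1}$ to that of $t^{-p}$, which is therefore zero. So there is a function $u$ whose only pole is $x$, of order $p$. In particular $\gamma_X\le p$.

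The map from $X$ to the curve with function field $\bar{\mathbb F}_p(u,w)$ is both totally ramified and unramified at $x$. It therefore has degree 1, and (CS) gives
$$g_X\le(p-1)(\gamma_X-1).$$

We also have $\gamma_X\le\gamma$. Indeed, $X$ defines a valuation of $\bar{\mathbb Q}_p(C)$ with residue field $\bar{\mathbb F}_p(X)$. Its restriction to a rational subfield of index $\gamma$ is a Gauss valuation. The residue field of that restriction is rational, of index at most $\gamma$ in $\bar{\mathbb F}_p(X)$.

Thus $g_X\le p\min(p,\gamma)$, which is at most $g/2$ because $p\le y$. ∎

**Proposition 5.2.** For every $\varepsilon>0$, the number of primes $p\le y$ inert in $K$ is $O_\varepsilon\big(D^\varepsilon+\log(2Nf)\big)$.

*Proof.* We estimate the stable Faltings height $h_F(J)$ from both sides.

*Lower bound.* Let $k$ be a number field over which $C$ has semistable reduction. The arithmetic Noether formula [Fa, MB] reads
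$$12[k:\mathbb Q]\,h_F(J)=\omega_{\rm Ar}^2+\sum_v\delta_v\log\operatorname{Nm}v+\sum_{\sigma:k\to\mathbb C}\big(\delta(C_\sigma)-4g\log2\pi\big).$$
Here $\delta_v$ counts the nodes in the geometric fibre of the minimal regular model. Wilms [Wi, Cor. 1.2] proves $\delta(C_\sigma)>-2g\log(2\pi^4)$. Zhang [Zh1, §5] proves
$$\omega_{\rm Ar}^2\ge\sum_v\epsilon_v\log\operatorname{Nm}v,$$
where $\epsilon_v$ is an invariant of the dual graph.

Since $J$ has CM, every dual graph is a tree. For a node $e$ of the stable fibre, let $n_e$ be its thickness times the ramification index $e_v$ of $v$ over ℚ. Let $i_e$ and $g-i_e$ be the genera on its two sides. Then [Zh2, §4]
$$\delta_v=\sum_en_e,\qquad\epsilon_v=\sum_en_e\Big(\frac{4i_e(g-i_e)}g-1\Big).$$
Writing $\operatorname{dist}$ for distance in the tree with edge lengths $n_e$, we get
$$\delta_v+\epsilon_v=\frac4g\sum_{\{X,X'\}}g_Xg_{X'}\operatorname{dist}(X,X')\ge0,$$
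where the sum is over unordered pairs of distinct components.

Let $\Sigma$ be the set of primes satisfying the hypotheses of Lemma 5.1. For $v\mid p$ with $p\in\Sigma$, that lemma gives
$$\delta_v+\epsilon_v\ge\frac4g\cdot\frac{e_v}{24}\cdot\frac{g^2-\sum g_X^2}{2}\ge\frac{g\,e_v}{24}.$$
Since $\sum_{v\mid p}e_v\log\operatorname{Nm}v=[k:\mathbb Q]\log p$, we conclude that
$$\frac1{24}\sum_{p\in\Sigma}\log p\le\frac{12\,h_F(J)}g+O(1),\tag{4}$$
with an absolute implied constant.

*Upper bound.* Let $E_0$ have CM by $\mathcal O_K$. Each $E_i$ admits an isogeny of degree $f$ to a conjugate of $E_0$. An isogeny changes $h_F$ by at most half the logarithm of its degree. Therefore
$$h_F(J)/g\le h_F(E_0)+\tfrac12\log f+\log N.\tag{5}$$

The height $h_F(E_0)$ is $O(1+h(j(E_0)))$, where $h$ is the Weil height. The conjugates of the algebraic integer $j(E_0)$ correspond to the reduced forms $(a,b,c)$ of discriminant $-D$, and they satisfy $\log^+|j|\ll\sqrt D/a$. The number of reduced forms with given $a$ is at most the number of divisors of $a$. Siegel's bound $h_K\gg_\varepsilon D^{1/2-\varepsilon}$ then gives
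$$h(j(E_0))\ll\frac{\sqrt D\,(\log D)^2}{h_K}\ll_\varepsilon D^\varepsilon .$$

Now combine (4) and (5), and note that only $O(\log(2Nf))$ primes divide $6Nf$. ∎

## 6. Proofs of Theorem B(2) and Corollary C

We use the following theorem of Pollack [Po, Thm. 1.1].

> For each $\varepsilon>0$ there is $\kappa>0$ such that, for every sufficiently large $m$ and every nontrivial Dirichlet character $\chi$ modulo $m$, more than $m^\kappa$ primes $p\le m^{1/(4\sqrt e)+\varepsilon}$ satisfy $\chi(p)\notin\{0,1\}$.

### Proof of Theorem B(2)

Since $g\le2y^2$, we may assume that $y$ exceeds a suitable absolute constant and that $d\le y^{2/7}$. Otherwise $g\ll d^7$.

Proposition 4.4 and Siegel's theorem give $D^{1/2-\varepsilon}\ll_\varepsilon y^{23/7}$. Now
$$\frac{46}7<6.58<4\sqrt e=6.594\ldots$$
By the first inequality, $D\le y^{6.58}$ for large $y$. Choose a multiple $m$ of $D$ with $y^{6.58}\le m\le2y^{6.58}$, and let $\chi$ be the character modulo $m$ induced by the quadratic character of $K$.

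By the second inequality and Pollack's theorem, there is an absolute $\kappa>0$ such that more than $y^\kappa$ primes $p\le y$ are inert in $K$. Proposition 5.2 with $\varepsilon=\kappa/14$, followed by Lemma 4.2, gives
$$y^\kappa\ll D^{\kappa/14}+\log(2Nf)\ll y^{\kappa/2}+\log y+\log 2N .$$
Hence $y\ll(\log2N)^{1/\kappa}$, which proves the genus bound.

For fixed $d$ and $N$, Lemma 4.2 now bounds $\#\operatorname{Pic}(\mathcal O)$. So there are finitely many orders $\mathcal O$, finitely many products $\prod E_i$, and finitely many quotients $J$ of these by subgroups killed by $N$. Each $J$ has finitely many principal polarizations up to isomorphism [NN]. Torelli's theorem completes the proof. ∎

### Proof of Corollary C

The CM cases are Theorem B(2) with $N=1$.

Without CM, Theorem B(1) bounds $g$. We have $(J,\lambda)\cong(E^g,S)$, where $S$ is an indecomposable positive definite unimodular symmetric integer matrix. For each $g$ there are finitely many such $S$ up to congruence.

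Fix $S$. Let $Z$ be the set of $j\in\mathbb A^1(\mathbb C)$ for which $(E_j^g,S)$ lies in the closure of the Jacobian locus in $\mathcal A_g$. This set is Zariski closed.

Suppose $1/2\in Z$. The curve $E_{1/2}$ has no CM, so $(E_{1/2}^g,S)$ is indecomposable. It is therefore the Jacobian of a smooth curve over a number field. But $E_{1/2}$ has potentially multiplicative reduction at 2, which contradicts the last assertion of Proposition 3.2.

So $Z$ is finite, and Torelli's theorem leaves finitely many curves. ∎
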